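\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\Ps}{\mathcal P}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Arr}{\mathrm{Arr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\dn}{\mathbin{\downarrow}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{Stack models of type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
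\begin{abstract}
We prove that every $\infty$-topos is the $\infty$-category of stacks for a
Grothendieck topology, and that it embeds fully, with its limits, colimits and
dependent products, into stacks on a poset. We also prove that intensional
Martin-L\"of type theory with function extensionality is complete for Kripke
models valued in $\infty$-groupoids.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the supply of models for intensional Martin-L\"of type
theory. In giving a $2$-categorical semantics for a truncation of that theory,
Garner~\cite{Garner} anticipated two further developments. One was a semantics
in infinite-dimensional categories for the untruncated theory. The other was a
family of \emph{prestack} and \emph{stack} models, to take over the work done
in the extensional case by presheaves and sheaves.

The first is now well advanced. A type theory with extensional dependent
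products presents a locally cartesian closed
$\infty$-category~\cite{Kapulkin}. The internal language conjectures
of~\cite{KL} are the subject of~\cite{KS,Cherradi,Maruyama}, and univalent type
theory can be interpreted in any $\infty$-topos~\cite{Shulman}. We take up the
second development, and ask how much of the infinite-dimensional semantics is
accounted for by stacks.

In dimension one there are three classical answers. Every left exact
localisation of a presheaf category is the category of sheaves for a
Grothendieck topology. Every such topos embeds fully into sheaves on a locale,
by an inverse image functor preserving dependent products~\cite{JM}. And
extensional type theory is complete for presheaves on posets, that is, for
Kripke models~\cite{Awodey,AR}. The first of these results persists in each
finite dimension; see~\cite{Street} and~\cite[\S6.4]{HTT}.

In infinite dimensions its proof breaks down. An $\infty$-topos is by definition
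an accessible left exact localisation of the prestacks on a small
$\infty$-category $C$. Such a localisation induces a topology on $C$, but may be
strictly smaller than the $\infty$-category of stacks for that
topology~\cite[\S6.5]{HTT}. The usual response is to ask for more than descent
along covering sieves. Descent along hypercovers yields the hypercomplete
$\infty$-toposes~\cite{TV}, whilst the higher sites of~\cite{ABFJ} reach all
$\infty$-toposes by allowing arbitrary maps of prestacks in place of sieves.
This leaves the question, posed by Rezk~\cite{Rezk}, of whether sieves would
have sufficed for a better choice of $C$. To our knowledge it has remained open.

We show that they do suffice: \emph{every $\infty$-topos is the
$\infty$-category of stacks for a Grothendieck topology on a small
$\infty$-category} (Theorem~\ref{main}). The topology can even be generated by
subobjects of the terminal prestack. In logical terms, every $\infty$-topos
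arises from a prestack model by forcing a set of closed propositions to be true.
It follows that the $\infty$-toposes are precisely the filtered colimits of
prestack categories among presentable $\infty$-categories
(Corollary~\ref{lazard}). We then obtain counterparts of the other two classical
results. Every $\infty$-topos embeds fully into stacks on a poset, preserving
limits, colimits and dependent products (Theorem~\ref{embedding}); and
intensional type theory with function extensionality is complete for prestacks
on posets (Theorem~\ref{complete}). No hypothesis of hypercompleteness is made
anywhere. On the other hand, we do not assert that our sites have finite limits
or that our topologies are subcanonical.

The proof of Theorem~\ref{main} starts from a device of SGA4~\cite[Expos\'e
VI]{SGA4}, by which a cofiltered limit of toposes is described on the total
category of a fibred site. When the indexing category is a poset, passage to the
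limit is effected by sieves alone, although it may impose relations which are
not topological at any one stage. Leinster's J\'onsson--Tarski
toposes~\cite{Leinster} rest on a similar observation. Our task is to show that
any left exact localisation can be produced by limits of this kind. The main
step is to arrange that the mapping spaces of $C$ are finite. The localisation
functor, written as a plus construction in the manner of~\cite{AL}, then becomes
a directed colimit of limit-preserving functors, and the directed set supplies
the sieves we need.

Section~\ref{prelim} fixes our conventions and reduces the problem to one about
\emph{presentations} of an $\infty$-topos. Section~\ref{structural} gives
several ways of improving a presentation, and combines them to construct the
site. Section~\ref{logical} deals with dependent products. There we cover an
arbitrary $\infty$-category by a poset, and deduce the embedding and
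completeness theorems.

\section{Prestacks, stacks and $\infty$-toposes}\label{prelim}

\subsection{Prestacks}
We work with the $\infty$-categories of~\cite{HTT}, and from now on call them
simply \emph{categories}. A space is \emph{finite} if it has the homotopy type
of a finite cell complex. Directed posets are non-empty.

\begin{Not}
A \emph{prestack} on a small category $C$ is a functor from $C^\op$ to spaces.
We write $\Ps(C)$ for the category of prestacks and $y$ for the Yoneda
embedding. A functor $p \colon D \to C$ induces adjoint functors
$p_! \dashv p^\ast \dashv p_\ast$, where $p^\ast$ is restriction. A natural
transformation $p \to q$ induces $q^\ast \to p^\ast$ and $p_\ast \to q_\ast$.
Comma categories are denoted by $\dn$.
\end{Not}

We shall use three standard facts.
\begin{enumerate}[(P1)]
\item The space $(p_!F)(c)$ is the colimit of $F$ over $(c \dn p)^\op$. If $p$
is a cartesian fibration, we may replace $c \dn p$ by the fibre over $c$. So
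$p_!$ is left exact whenever all these comma categories, or all these fibres,
are cofiltered.
\item For a small diagram $G \colon J \to \Ps(C)$, the category $y \dn G$ of
triples $(c, j, yc \to Gj)$ is a cocartesian fibration over $J$. The colimit of
the functor sending such a triple to $yc$ is $\colim G$, as we see by first
taking colimits over the fibres.
\item The \emph{cograph} of $h \colon A \to B$ is the cocartesian fibration over
$[1]$ classified by $h$. A functor out of it amounts to functors $f$ on $A$ and
$g$ on $B$ with a transformation $f \to gh$~\cite{GHN}. The \emph{total
category} of a tower $(r_n \colon C_{n+1} \to C_n)$ is the corresponding
cocartesian fibration over $\mathbb N^\op$, and is obtained by gluing the
cographs end to end. A functor out of it is thus a sequence of functors $f_n$
with transformations $f_{n+1} \to f_n r_n$; and a prestack on it is a sequence
of prestacks $F_n$ with maps $r_n^\ast F_n \to F_{n+1}$.
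\end{enumerate}

\subsection{Stacks}
Given a Grothendieck topology on $C$, a \emph{stack} is a prestack $X$ for which
$X(c) \to \Map(S, X)$ is invertible whenever $S \subset yc$ is a covering sieve.
These are the sheaves of~\cite[\S6.2.2]{HTT}.

By an \emph{open} of $C$ we mean a subobject $U$ of the terminal prestack, which
we may also regard as a full subcategory of $C$. The prestacks $X$ for which
$X \to X^U$ is invertible are those obtained by right Kan extension from $U$.
They form a left exact localisation of $\Ps(C)$ equivalent to $\Ps(U)$. For a
set $\U$ of opens, we write $\Ps(C)_\U$ for the intersection of these
localisations.

\begin{Prop}\label{opens}
The category $\Ps(C)_\U$ is the category of stacks for a Grothendieck topology
on $C$.
\end{Prop}
\begin{proof}
It is a left exact localisation, being a small intersection of
such~\cite[\S6.3.3]{HTT}. It is generated by the monomorphisms
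$U \times yc \to yc$, for $U \in \U$ and $c \in C$. So it is a topological
localisation, and these correspond to Grothendieck topologies
by~\cite[Proposition~6.2.2.17]{HTT}.
\end{proof}

\subsection{Presentations}
Fix an $\infty$-topos $\X$. A functor $e_C \colon C \to \X$ from a small
category extends to a cocontinuous functor $\sigma_C \colon \Ps(C) \to \X$,
whose right adjoint is given by $\rho_C W = \X(e_C{-}, W)$. We drop the
subscripts when there is only one category in play.

\begin{Defn}
The pair $(C, e_C)$ is a \emph{presentation} if $\sigma$ is left exact and
$\rho$ is fully faithful. In this case:
\begin{itemize}
\item a map of prestacks is a \emph{local equivalence} if $\sigma$ inverts it;
\item a prestack is \emph{local} if it lies in the essential image of $\rho$;
\item an open $U$ is \emph{dense} if $U \to 1$ is a local equivalence;
\item a prestack $X$ is \emph{saturated} if $X \to X^U$ is invertible for every
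dense $U$.
\end{itemize}
\end{Defn}

By the definition of $\infty$-topos, $\X$ has a presentation. In any
presentation, local prestacks are closed under limits. They are also saturated,
since $U \times A \to A$ is a local equivalence for every dense $U$ and every
$A$. In view of Proposition~\ref{opens}, we shall have exhibited $\X$ as a
category of stacks once we find a presentation in which \emph{every saturated
prestack is local}.

\section{Stack models: structural aspects}\label{structural}

\subsection{Refinements}
We first need a way of comparing presentations. A functor $p \colon D \to C$
together with a transformation $\theta \colon e_D \to e_C\, p$ gives rise to a
composite
\begin{equation}\label{comparison}
  \sigma_D\, p^\ast \to \sigma_C\, p_!\, p^\ast \to \sigma_C\text.
\end{equation}

\begin{Defn}
A pair $(p, \theta)$ between presentations is a \emph{refinement}
if~\eqref{comparison} is invertible. It is \emph{strict} if $e_D = e_C\, p$ and
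$\theta$ is the identity.
\end{Defn}

Both ends of~\eqref{comparison} are cocontinuous, so it is enough to test the
condition on representables. There it says that $e_C(c)$ is the colimit of $e_D$
over $p \dn c$. Refinements are closed under composition. Taking right adjoints
in~\eqref{comparison} gives $\rho_C \simeq p_\ast \rho_D$. Hence for a
refinement $p$, \emph{the functor $p_\ast$ restricts to an equivalence between
the categories of local prestacks}.

\begin{Lem}\label{recognise}
Let $C$ be a presentation and $p \colon D \to C$ a functor from a small
category. Suppose that $\sigma_C\, p_!$ is left exact, and that each counit
$p_!\, p^\ast yc \to yc$ is a local equivalence. Then $(D, e_C\, p)$ is a
presentation and $p$ is a strict refinement.
\end{Lem}
\begin{proof}
We have $\sigma_D = \sigma_C\, p_!$ and $\rho_D = p^\ast \rho_C$. The second
hypothesis makes~\eqref{comparison} invertible. So the counit
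$\sigma_D \rho_D \to \sigma_C \rho_C \to \id$ is invertible, and $\rho_D$ is
fully faithful.
\end{proof}

\subsection{Gluing presentations}
Let $I$ be a directed poset and $D \to I^\op$ a small cocartesian fibration,
with fibres $C_i$ and transition functors $r_{ji} \colon C_j \to C_i$ for
$j \geqslant i$. We say that the objects of $C_i$ have \emph{level} $i$. We
write $F_i$ for the restriction to $C_i$ of a prestack $F$ on $D$, and $U_i$ for
the open of $D$ consisting of the objects of level $\geqslant i$.

A functor $e \colon D \to \X$ restricts to functors $e_i$ on the fibres, and the
cocartesian arrows provide transformations $e_j \to e_i\, r_{ji}$. We call
$(D, e)$ a \emph{directed system} if these make each $C_i$ a presentation and
each $r_{ji}$ a refinement.

\begin{Prop}\label{glue}
Let $(D, e)$ be a directed system.
\begin{enumerate}[(i)]
\item $(D, e)$ is a presentation, and each $U_i$ is dense.
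\item A pair $(p, \theta)$ from $D$ to a presentation $C$ is a refinement
provided that its restriction to each $C_i$ is one.
\item If $X \in \Ps(D)$ is saturated, then each $X_i$ is saturated and each map
$X_i \to (r_{ji})_\ast X_j$ is invertible.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $D_{\leqslant i}$ be the full subcategory on the objects of level
$\leqslant i$. Write $\sigma_i$ and $\sigma_{\leqslant i}$ for the cocontinuous
extensions of $e$ to prestacks on $C_i$ and on $D_{\leqslant i}$. For
$G \in \Ps(D_{\leqslant i})$ there is a canonical map
\begin{equation}\label{toplevel}
  \sigma_i(G_i) \to \sigma_{\leqslant i}(G)\text,
\end{equation}
both of whose sides are cocontinuous in $G$. If $G$ is represented by an object
$c$ of level $h \leqslant i$, this is the map
$\sigma_i(r_{ih}^\ast\, yc) \to e(c)$, which is invertible because $r_{ih}$ is a
refinement. So~\eqref{toplevel} is always invertible. Next, the category of
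elements of $F \in \Ps(D)$ is the directed union of its parts over the
$D_{\leqslant i}$, whence
\begin{equation}\label{union}
  \sigma_D F \simeq \colim_{i \in I}\, \sigma_{\leqslant i}(F|_{D_{\leqslant i}})\text.
\end{equation}
By~\eqref{toplevel}, each term on the right is left exact in $F$. Filtered
colimits in $\X$ are left exact, and so $\sigma_D$ is too.

Together, \eqref{toplevel} and~\eqref{union} show that a map $\sigma_D F \to W$
is invertible if all the composites $\sigma_i F_i \to \sigma_D F \to W$ are.
Applying this to the counit $\sigma_D \rho_D W \to W$ shows that $\rho_D$ is
fully faithful, so that $D$ is a presentation. Applying it
to~\eqref{comparison} proves~(ii).

For the rest, let $\ell_i \colon \Ps(C_i) \to \Ps(D)$ be left Kan extension. By
checking on representables we find that
\begin{equation}\label{lan}
  (\ell_i A)_j \simeq
  \begin{cases} r_{ji}^\ast A & \text{if } j \geqslant i\text,\\
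  \varnothing & \text{otherwise.} \end{cases}
\end{equation}
So $\ell_i$ preserves binary products and takes opens to opens. Since
$\sigma_D\, \ell_i \simeq \sigma_i$, it takes dense opens to dense opens. In
particular $U_i = \ell_i 1$ is dense, which completes~(i).

Now let $X$ be saturated. For a dense open $V$ of $C_i$, the functor
$\Map(-, X)$ inverts the map
$\ell_i(V \times A) \simeq \ell_i V \times \ell_i A \to \ell_i A$; so $X_i$ is
saturated. For $j \geqslant i$, it also inverts
$\ell_j(r_{ji}^\ast A) \simeq U_j \times \ell_i A \to \ell_i A$; so
$X_i \simeq (r_{ji})_\ast X_j$.
\end{proof}

\subsection{Presentations with finite mapping spaces}
Our next construction adjoins cones freely, much as in Deligne's replacement of
a filtered category by a directed set~\cite[Expos\'e I, 8.1.6]{SGA4}.

\begin{Prop}\label{finite}
Every presentation $C$ has a strict refinement $q \colon B \to C$ in which all
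mapping spaces of $B$ are finite.
\end{Prop}
\begin{proof}
We define categories $B_n$ over $C$, starting from $B_0 = \varnothing$. Consider
the pairs consisting of a diagram $g \colon K \to B_n$, where $K$ is a finite
simplicial set, and an extension of $K \to B_n \to C$ to a cone
$K^\triangleleft \to C$. Choose one such pair from each equivalence class, and
form $B_{n+1}$ by pushing out the coproduct of the corresponding inclusions
$K \to K^\triangleleft$. The chosen cones define the functor $B_{n+1} \to C$.

The mapping spaces in such a pushout are given by
straightening~\cite[\S2.2.1]{HTT}. The functor $B_n \to B_{n+1}$ is fully
faithful. A new vertex $x$ has a contractible space of endomorphisms, receives
no map from any other object, and satisfies
\[
  B_{n+1}(x, z) \simeq \colim_{k \in K^\op} B_n(gk, z) \qquad (z \in B_n)\text.
\]
By induction all mapping spaces of $B_n$ are finite. The same then holds for the
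union $B$, which comes with a functor $q \colon B \to C$.

Fix $c \in C$, and let $J$ be the full subcategory of $c \dn q$ on the
invertible maps $c \to qx$. A finite diagram in $c \dn q$ is a pair of the kind
considered above, for some $n$. It therefore has a cone with vertex in $J$. This
shows that $c \dn q$ is cofiltered, so that $q_!$ is left exact by (P1). It also
shows that $J$ is cofiltered, as is $J \dn z$ for each $z \in c \dn q$. So the
colimit
\[
  (q_!\, q^\ast F)(c) \simeq \colim_{c \to qx} F(qx)
\]
may be taken over the weakly contractible category $J^\op$, where each term maps
to $F(c)$ by an equivalence. Thus $q_!\, q^\ast F \to F$ is invertible, and
Lemma~\ref{recognise} applies.
\end{proof}

\subsection{A formula for the localisation}\label{formula}
In this subsection and the next, $C$ is a presentation with finite mapping
spaces. Write $L = \rho\sigma$. As $L$ and the finite limit functors are
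accessible, we may choose a regular cardinal $\kappa$ such that $L$ preserves
$\kappa$-filtered colimits, and such that the $\kappa$-compact prestacks are
closed under $L$ and under finite limits~\cite[\S5.4.2]{HTT}.

For $d \in C$, let $\Cov(d)$ be the full subcategory of $\Ps(C)/yd$ on the local
equivalences $A \to yd$ with $A$ $\kappa$-compact. It is essentially small and
has finite limits. We think of its objects as generalised covers of $d$. The
following lemma is a familiar calculation with fractions; compare~\cite{AL}.

\begin{Lem}\label{plus}
For each prestack $Y$, the map
\[
  \colim_{A \in \Cov(d)^\op} \Map(A, Y) \to
  \colim_{A \in \Cov(d)^\op} \Map(A, LY) \simeq (LY)(d)
\]
is invertible.
\end{Lem}
\begin{proof}
Both sides preserve $\kappa$-filtered colimits in $Y$, so we may assume that $Y$
is $\kappa$-compact. Given a point $yd \to LY$, the pullback
$A_0 = yd \times_{LY} Y$ lies in $\Cov(d)$. The fibre of our map over this point
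is the colimit of the spaces $\Map_{/yd}(A, A_0)$. This is the colimit of a
representable prestack on $\Cov(d)$, and so is contractible.
\end{proof}

The finiteness of the mapping spaces allows us to use a single indexing set for
all objects $d$ at once.

\begin{Prop}\label{uniform}
There are a directed poset $I$, a functor
$\Phi \colon C \times I^\op \to \Ps(C)$ with $\kappa$-compact values, and local
equivalences $\Phi_t d \to yd$ natural in $(d, t)$, such that the prestack
\begin{equation}\label{Lformula}
  d \mapsto \colim_{t \in I} \Map(\Phi_t d, Y)
\end{equation}
is local for every $Y \in \Ps(C)$.
\end{Prop}
\begin{proof}
Let $\R$ be the category of functors $\Psi \colon C \to \Ps(C)$ equipped with a
transformation $\Psi \to y$ whose component at each $d$ lies in $\Cov(d)$. It is
essentially small and has finite limits, and hence is cofiltered.

We claim that evaluation $\R \to \Cov(d)$ has a right adjoint. On the ambient
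slice categories, the right adjoint is computed by right Kan extension, and
sends $A \to yd$ to the functor
\[
  c \;\mapsto\; yc \times_{(yd)^{C(c,d)}} A^{C(c,d)}\text.
\]
Since $C(c,d)$ is finite, the powers appearing here are finite limits. So if
$A \in \Cov(d)$, the displayed prestack is $\kappa$-compact and its projection
to $yc$ is a local equivalence. This proves the claim, and it follows that
$\R^\op \to \Cov(d)^\op$ is cofinal.

Now choose a directed poset $I$ with a cofinal functor
$I \to \R^\op$~\cite[\S5.3.1]{HTT}, and let $\Phi$ be the resulting diagram. By
cofinality and Lemma~\ref{plus}, the natural map from~\eqref{Lformula} to
$\colim_t \Map(\Phi_t{-}, LY) \simeq LY$ is invertible at every $d$.
\end{proof}

\subsection{A presentation by elements of covers}\label{elements}
With $\Phi$ as in Proposition~\ref{uniform}, put $C' = y \dn \Phi$. Its objects
are quadruples $(c, d, t, \xi)$ with $\xi \colon yc \to \Phi_t d$. There are two
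projections $\pi, \nu \colon C' \to C$, which pick out $c$ and $d$ respectively,
and the composites $yc \to \Phi_t d \to yd$ define a transformation
$\alpha \colon \pi \to \nu$. We equip $C'$ with the functor $e_C\, \pi$ to $\X$.

The projection $C' \to I^\op$ is a cocartesian fibration with fibres
$C_t = y \dn \Phi_t$. We shall show that it is a directed system. Most of the
calculations needed are instances of a single one. For $s \geqslant t$, there is
an evident functor
\[
  k_s \colon C_s \to \Ps(C) \dn \Phi_t\text,
\]
which is fully faithful when $s = t$. Let $z = (A \to \Phi_t d_0)$ be an object
of its codomain. Then $k_s \dn z$ is the category $y \dn G$, where
$G \colon C/d_0 \to \Ps(C)$ sends $d \to d_0$ to
$\Phi_s d \times_{\Phi_t d_0} A$. As $C/d_0$ has a terminal object, (P2) gives
\begin{equation}\label{calc}
  \colim_{k_s \dn z}\, y\pi \;\simeq\; \Phi_s d_0 \times_{\Phi_t d_0} A\text.
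\end{equation}

\begin{Lem}\label{lex}
For each $t$, the functor $\sigma_t = \sigma_C\, \pi_! \colon \Ps(C_t) \to \X$
is left exact.
\end{Lem}
\begin{proof}
We embed $C_t$ in a larger category for which the result is evident. Define
$H \colon \Arr(C) \to \Ps(C)$ on the arrow category by
\[
  H(f \colon c \to d) = yc \times_{yd} \Phi_t d\text.
\]
This is $\kappa$-compact, and its projection to $yc$ is a local equivalence. Let
$C^+$ be the full subcategory of $\Ps(C) \dn H$ on those pairs $(f, A \to Hf)$
in which $A$ is $\kappa$-compact and $A \to Hf$ is a local equivalence.

The projection $\lambda \colon C^+ \to \Arr(C)$ is a cartesian fibration, with
reindexing given by pullback, and its fibres have finite limits. The functor
$\dom \colon \Arr(C) \to C$ is a cartesian fibration whose fibres have initial
objects. In both cases the fibres are cofiltered, and so by (P1) the functor
\[
  \sigma^+ = \sigma_C \circ \dom_! \circ \lambda_! \colon \Ps(C^+) \to \X
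\]
is left exact.

An object $x = (c, d, \xi)$ of $C_t$ determines the arrow
$\alpha_x \colon c \to d$ and a section $yc \to H\alpha_x$ of the projection.
This section is a local equivalence, so we obtain a functor
$j \colon C_t \to C^+$ with $\sigma^+ j_! \simeq \sigma_t$. There is also a
forgetful functor $u \colon C^+ \to \Ps(C) \dn \Phi_t$, with $uj = k_t$.

Let $w = (f_0 \colon c_0 \to d_0,\ A \to Hf_0)$ be an object of $C^+$. Then
\[
  C^+(jx, w) = \Arr(C)(\alpha_x, f_0) \times_{(Hf_0)(c)} A(c)\text.
\]
Here the map $\Arr(C)(\alpha_x, f_0) \to (Hf_0)(c)$ is obtained from the map
$C(d, d_0) \to (\Phi_t d_0)(c)$ induced by $\xi$, by base change along
$C(c, c_0) \to C(c, d_0)$. Therefore
\[
  C^+(jx, w) \simeq C(d, d_0) \times_{(\Phi_t d_0)(c)} A(c) = \Map(k_t x, uw)\text,
\]
the equivalence being induced by $u$. It follows that $j$ is fully faithful, and
that $j \dn w \simeq k_t \dn uw$.

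By~\eqref{calc}, the image under $\sigma^+$ of the counit
$j_!\, j^\ast yw \to yw$ is now the image under $\sigma_C$ of $A \to yc_0$,
which is invertible. By cocontinuity, $\sigma_t\, j^\ast \simeq \sigma^+$. Since
$j$ is fully faithful, we conclude that
$\sigma_t \simeq \sigma_t\, j^\ast j_\ast \simeq \sigma^+ j_\ast$, a composite
of left exact functors.
\end{proof}

\begin{Prop}\label{system}
The fibration $C' \to I^\op$ is a directed system. Moreover $\pi$ is a strict
refinement $C' \to C$, and $(\nu, e_C\alpha)$ is a refinement.
\end{Prop}
\begin{proof}
Fix $t$, and consider first the restrictions of $\pi$ and $\nu$ to $C_t$. For
$c_0 \in C$, the category $\pi \dn c_0$ is $y \dn G$, where
$Gd = \Phi_t d \times yc_0$. So by (P2),
\[
  \pi_!\, \pi^\ast yc_0 \simeq \big(\colim_{d \in C} \Phi_t d\big) \times yc_0\text.
\]
The map $\colim_d \Phi_t d \to \colim_d yd \simeq 1$ is a local equivalence, and
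hence so is the counit $\pi_!\, \pi^\ast yc_0 \to yc_0$. By
Lemmas~\ref{recognise} and~\ref{lex}, $C_t$ is a presentation and $\pi$ is a
strict refinement on it.

Next, $\nu \dn d_0$ is the category $k_t \dn z$ for $z$ the identity of
$\Phi_t d_0$. By~\eqref{calc}, the comparison~\eqref{comparison} for $\nu$ at
$yd_0$ is the image under $\sigma_C$ of $\Phi_t d_0 \to yd_0$, and so is
invertible.

Finally, let $s \geqslant t$. By~\eqref{calc} again, the comparison for the
transition functor $C_s \to C_t$ at an object $(c_0, d_0, \xi)$ is the image
under $\sigma_C$ of
\[
  \Phi_s d_0 \times_{\Phi_t d_0} yc_0 \to yc_0\text.
\]
This is a pullback of the local equivalence $\Phi_s d_0 \to \Phi_t d_0$. So we
have a directed system, and the claims about $\pi$ and $\nu$ on $C'$ follow from
Proposition~\ref{glue}(ii).
\end{proof}

We come to the property for which $C'$ was made. It is here that a condition
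involving only opens first gives information about arbitrary local equivalences.

\begin{Prop}\label{factor}
If $X \in \Ps(C')$ is saturated, then the map $\pi_\ast X \to \nu_\ast X$
induced by $\alpha$ factors through a local prestack.
\end{Prop}
\begin{proof}
Restricting the representable prestack at $(d, t)$ along the projection
$C' \to C \times I^\op$ gives $U_t \times \nu^\ast yd$. An element of this at
$(c, d', s, \xi)$ is an arrow $(d', s) \to (d, t)$, along which we may push
$\xi$ forward to an element of $(\Phi_t d)(c)$. We thereby obtain a commutative
square, natural in $(d, t)$:
\[
\begin{array}{ccc}
  U_t \times \nu^\ast yd & \longrightarrow & \pi^\ast \Phi_t d\\[2pt]
  \big\downarrow & & \big\downarrow\\[2pt]
  \nu^\ast yd & \xrightarrow{\ \alpha^\ast\ } & \pi^\ast yd\rlap{\,.}
\end{array}
\]
Since $U_t$ is dense and $X$ is saturated, the functor $\Map(-, X)$ inverts the
left-hand side. Applying this functor and taking the colimit over $t \in I$, we
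factor the map in question as
\[
  \pi_\ast X \to \colim_{t \in I} \Map(\Phi_t{-}, \pi_\ast X) \to \nu_\ast X\text.
\]
The middle term is local by Proposition~\ref{uniform}.
\end{proof}

\subsection{The site}
We now iterate twice. The first iteration converts the factorisation just
obtained into locality of a direct image.

\begin{Prop}\label{inner}
Every presentation $C$ has a strict refinement $p \colon D \to C$ such that
$p_\ast$ takes saturated prestacks to local ones.
\end{Prop}
\begin{proof}
Put $C_0 = C$. Given $C_n$, take $q \colon B \to C_n$ as in
Proposition~\ref{finite}, and let $C_{n+1} = B'$ be the result of applying
\S\ref{elements} to $B$. Composing its projections with $q$ gives a strict
refinement $\pi_n \colon C_{n+1} \to C_n$, a functor
$\nu_n \colon C_{n+1} \to C_n$, and a transformation
$\alpha_n \colon \pi_n \to \nu_n$ which makes $\nu_n$ a refinement. Since
$q_\ast$ preserves local prestacks, the conclusion of Proposition~\ref{factor}
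holds for $\alpha_n$.

Let $D$ be the total category of the tower formed by the functors $\nu_n$. To
map it to $C$ we use the other projections. Put
$p_n = \pi_0 \cdots \pi_{n-1} \colon C_n \to C$. By (P3), the transformations
\[
  p_n \alpha_n \colon p_{n+1} = p_n \pi_n \to p_n \nu_n
\]
assemble these into a functor $p \colon D \to C$. Then $(D, e_C\, p)$ is a
directed system, and each $p_n$ is a strict refinement. So $p$ is a strict
refinement by Proposition~\ref{glue}.

Let $X \in \Ps(D)$ be saturated. For $A \in \Ps(C)$, the prestack $p^\ast A$ has
components $p_n^\ast A$, with structure maps induced by the $\alpha_n$.
Computing $\Map(p^\ast A, X)$ by (P3), we find that $p_\ast X$ is the limit of
the infinite zigzag whose $n$th segment is
\[
  (p_n)_\ast X_n \longrightarrow (p_n)_\ast (\nu_n)_\ast X_{n+1}
  \longleftarrow (p_n)_\ast (\pi_n)_\ast X_{n+1} = (p_{n+1})_\ast X_{n+1}\text.
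\]
By Proposition~\ref{glue}(iii), the first arrow is invertible and $X_{n+1}$ is
saturated. The second arrow is induced by $\alpha_n$. It factors through a local
prestack, by Proposition~\ref{factor} and because $(p_n)_\ast$ preserves local
prestacks.

So $p_\ast X$ is the limit of a tower each of whose maps factors through a local
prestack. Inserting these intermediate terms and discarding the original ones
does not change the limit. Hence $p_\ast X$ is a limit of local prestacks, and
is local.
\end{proof}

The second iteration disposes of the direct image.

\begin{Thm}\label{main}
For every $\infty$-topos $\X$ there are a small category $E$ and a set $\U$ of
opens of $E$ such that $\X \simeq \Ps(E)_\U$. In particular, $\X$ is the
category of stacks for a Grothendieck topology on $E$.
\end{Thm}
\begin{proof}
Starting from any presentation $D_0$, use Proposition~\ref{inner} repeatedly to
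obtain a tower of strict refinements $p_n \colon D_{n+1} \to D_n$. Its total
category $E$ is a presentation by Proposition~\ref{glue}(i). We show that every
saturated prestack on $E$ is local.

Let $\mathcal Z \subset \Ps(E)$ be the full subcategory of those $F$ for which
each $F_n$ is local and each $F_n \to (p_n)_\ast F_{n+1}$ is invertible. If $X$
is saturated, then Proposition~\ref{glue}(iii) gives
$X_n \simeq (p_n)_\ast X_{n+1}$ with $X_{n+1}$ saturated, so that $X_n$ is local
by the choice of $p_n$. Thus $\mathcal Z$ contains all saturated prestacks.

By (P3), $\mathcal Z$ is the limit of the categories of local prestacks on the
$D_n$, taken along the functors $(p_n)_\ast$. These functors are equivalences,
so $F \mapsto F_0$ is fully faithful on $\mathcal Z$. Now let $X$ be saturated,
and write $X_0 \simeq \rho_{D_0} W$. The local prestack $\rho_E W$ is also
saturated, and its restriction to $D_0$ is $\rho_{D_0} W$. Hence
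$X \simeq \rho_E W$.

It follows that $\rho_E$ is an equivalence $\X \simeq \Ps(E)_\U$, where $\U$ is
the set of dense opens. The last assertion is Proposition~\ref{opens}.
\end{proof}

\begin{Rk}
In the internal type theory of $\Ps(E)$, an open $U$ is a closed proposition,
and $X \to X^U$ is invertible just when $X$ is $U$-null. Nullification at a
family of propositions is what~\cite{RSS} calls a \emph{topological modality}.
So every $\infty$-topos consists of the modal types for a topological modality
on a prestack model.
\end{Rk}

\subsection{A characterisation of $\infty$-toposes}
Prestack categories are free cocompletions, so the following may be compared
with Lazard's description of flat modules as filtered colimits of free ones.
Write $\mathrm{Pr}^L$ for the category of presentable categories and
cocontinuous functors. No exactness is required of the functors in the diagram.

\begin{Cor}\label{lazard}
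A category is an $\infty$-topos if and only if it is the colimit in
$\mathrm{Pr}^L$ of a small filtered diagram of prestack categories.
\end{Cor}
\begin{proof}
Colimits in $\mathrm{Pr}^L$ are limits along the right
adjoints~\cite[\S5.5.3]{HTT}. The dense opens in Theorem~\ref{main} are closed
under finite intersections. So $\X$, being the intersection of the subcategories
$\Ps(U)$, is their filtered colimit along the restriction functors.

Conversely, consider a filtered diagram of cocontinuous functors
$f_{ij} \colon \Ps(C_i) \to \Ps(C_j)$. We may suppose it indexed by a directed
poset $I$. We may also suppose that $I$ has binary joins, since any directed
poset receives a cofinal monotone map from its poset of finite subsets.

Let $\mathcal T$ be the category of sections of the associated fibration over
$I$. Its objects are families $(F_i)$ with coherent maps $f_{ij} F_i \to F_j$,
and its limits and colimits are computed levelwise. Evaluation at $i$ has a left
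adjoint $\ell_i$, given by~\eqref{lan} with $f_{ij}$ in place of $r_{ji}^\ast$.
The functors corepresented by the objects $\ell_i\, yc$ are cocontinuous and
jointly conservative, so $\mathcal T$ is a prestack
category~\cite[\S5.1.6]{HTT}.

Let $U_j \in \mathcal T$ be terminal at the levels $\geqslant j$ and empty
elsewhere. It is subterminal, and
$U_j \times \ell_i A \simeq \ell_k(f_{ik} A)$ for $k = i \vee j$. Hence
$F \simeq F^{U_j}$ for all $j$ just when each transpose of a structure map
$f_{ik} F_i \to F_k$ is invertible. Such $F$ form the colimit of our diagram,
which is therefore an $\infty$-topos by Proposition~\ref{opens}.
\end{proof}

\begin{Rk}
Parametrised spectra illustrate the mechanism. Retractive spaces form a prestack
category, and parametrised spectra are the colimit of a sequence of copies of it
along fibrewise suspension. In this case $\mathcal T$ is the category of
parametrised sequential prespectra. The stack condition for the opens $U_j$ says
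that each level is the fibrewise loop space of the next.
\end{Rk}

\section{Stack models: logical aspects}\label{logical}

\subsection{Dependent products}
Restriction of prestacks always preserves limits and colimits. To compare models
of type theory we need it to preserve dependent products as well. For
$p \colon D \to C$ and $x \in D$, write $p_x \colon D/x \to C/px$ for the
induced functor.

\begin{Lem}\label{products}
If each $p_x^\ast$ is fully faithful, then $p^\ast$ preserves dependent
products.
\end{Lem}
\begin{proof}
Let $Z \to Y$ and $g \colon Y \to X$ be maps in $\Ps(C)$, and let
$a \in X(px)$. The fibre of $(\Pi_g Z)(px)$ over $a$ is the space of sections of
$a^\ast Z \to a^\ast Y$ in $\Ps(C)/y(px) \simeq \Ps(C/px)$. The fibre of
$(\Pi_{p^\ast g}\, p^\ast Z)(x)$ over $a$ is the space of sections of the image
of that map under $p_x^\ast$. The comparison between them is induced by
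$p_x^\ast$, and so is invertible.
\end{proof}

To test the hypothesis we use a standard criterion. Given $f \colon A \to B$ and
an arrow $v \colon b' \to b$ of $B$, let $F(f, v)$ be the category of
factorisations $b' \to fa \to b$ of $v$. It is a right fibration over
$b' \dn f$, whose fibre is contractible over any invertible $b' \to fa$. By
(P1), its classifying space is the fibre over $v$ of the counit
$(f_!\, f^\ast yb)(b') \to B(b', b)$. So \emph{$f^\ast$ is fully faithful if
every $F(f, v)$ is weakly contractible}.

\subsection{Covering a category by a poset}
Every category is a localisation of a poset~\cite{BK}, which gives a fully
faithful restriction functor. We need this property for all slices at once. Like
Diaconescu's cover~\cite{Diaconescu}, our poset is grown downwards, but we
attach whole diagrams at each step instead of single arrows.

\begin{Prop}\label{poset}
For each small category $C$ with a terminal object, there are a poset $P$ and a
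functor $p \colon P \to C$ such that $p^\ast$ is fully faithful and preserves
dependent products.
\end{Prop}
\begin{proof}
We construct posets $P_0 \subset P_1 \subset \cdots$ with compatible functors
$p^n \colon P_n \to C$. Let $P_0$ have a single element $\top$, sent to the
terminal object.

Suppose $P_n$ given. Consider $x \in P_n$ and an arrow $v \colon b' \to b$ of
$C/p^n x$, and write $b'$ as $c' \to p^n x$. Choose a poset $K$ and a functor
\[
  g \colon K \to F(p^n_x, v)
\]
which is a weak homotopy equivalence. This is possible because every small
category receives a cofinal functor from a poset~\cite[\S4.2.3]{HTT}. The
composite $K \to b' \dn p^n_x$ determines a monotone map
$h \colon K^\triangleright \to P_n$ taking the cone point to $x$. It also
determines a transformation from the constant functor at $c'$ to $p^n h$, whose
component at the cone point is $b'$.

Make such a choice for every $x$ and every equivalence class of arrows $v$. Let
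$P_{n+1}$ be the cograph of the resulting map
$\coprod K^\triangleright \to P_n$. It is a poset, in which a new element $a$
lies below an old element $z$ just when $h(a) \leqslant z$. By (P3), the
transformations above extend $p^n$ to a functor $p^{n+1}$ which is constant at
$c'$ on $K^\triangleright$.

We claim that the inclusion $F(p^n_x, v) \to F(p^{n+1}_x, v)$ is homotopic to a
constant map. It suffices to show this for its composite with $g$. Every element
$a$ of $K^\triangleright$ lies below $x$, and $p^{n+1}_x a = b'$. So we have a
functor
\[
  m \colon K^\triangleright \to b' \dn p^{n+1}_x\text, \qquad a \mapsto (a, \id_{b'})\text.
\]
The relations $a \leqslant h(a)$ give a transformation from $m|_K$ to the
projection of $g$. We lift it along the right fibration
$F(p^{n+1}_x, v) \to b' \dn p^{n+1}_x$ to obtain a transformation $g' \to g$,
where $g'$ factors through the pullback of that fibration along $m$. This
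pullback has contractible fibres, and so is equivalent to $K^\triangleright$,
which is weakly contractible. The claim follows.

Let $p \colon P \to C$ be the union of the $p^n$. Each $F(p_x, v)$ is now the
union of a sequence of null-homotopic inclusions, and so is weakly contractible.
Hence each $p_x^\ast$ is fully faithful, and Lemma~\ref{products} applies.
Finally, $\top$ is the greatest element of $P$, so that $p$ may be identified
with $p_\top$. Thus $p^\ast$ is fully faithful.
\end{proof}

\subsection{The embedding theorem}
Because Theorem~\ref{main} describes an $\infty$-topos by means of exponentials,
it combines directly with Proposition~\ref{poset}.

\begin{Thm}\label{embedding}
For every $\infty$-topos $\X$ there are a poset $P$, a Grothendieck topology on
$P$ with category of stacks $\Y$, and a fully faithful functor $\X \to \Y$ which
preserves small limits, small colimits and dependent products.
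\end{Thm}
\begin{proof}
By Theorem~\ref{main} we may write $\X = \Ps(C)_\U$. We may assume that $C$ has
a terminal object. Indeed, $C$ and all its opens are opens of
$C^\triangleright$, and $\Ps(C)_\U \simeq \Ps(C^\triangleright)_{\U \cup \{C\}}$.

Take $p \colon P \to C$ as in Proposition~\ref{poset}, and put
$\Y = \Ps(P)_{p^\ast\U}$. This is a category of stacks by
Proposition~\ref{opens}. Since $p^\ast$ preserves exponentials, it maps $\X$
into $\Y$. Since it preserves products, its right adjoint $p_\ast$ maps $\Y$
into $\X$. So $p^\ast \colon \X \to \Y$ is a fully faithful left adjoint. It
preserves limits and dependent products because, in a left exact localisation,
these are computed as in the ambient category.
\end{proof}

\begin{Rk}
The poset $P$ need not have finite meets. So although $\Y$ is generated under
colimits by subterminal objects, we do not claim that it is the category of
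stacks on a locale.
\end{Rk}

\subsection{Completeness}
By a \emph{type theory} $\mathrm T$ we mean a contextual category with unit
types, dependent sums, intensional identity types, and dependent products
satisfying the $\eta$-rule and function extensionality. This includes the
extensions of Martin-L\"of's calculus by arbitrary constants and axioms.

Let $\Cl(\mathrm T)$ be the localisation of the category of contexts at the
homotopy equivalences. We need two facts about it. First, it is locally
cartesian closed~\cite{Kapulkin}. Secondly, the arrows of its homotopy category
are the context morphisms modulo propositional equality~\cite[\S2.2]{KL}, where
equality is expressed using the identity contexts of~\cite{Garner}. In
particular, a type $\Gamma \vdash A$ is inhabited if and only if
$\Gamma.A \to \Gamma$ has a section in $\Cl(\mathrm T)$, since a section up to
homotopy can be made strict by transport.

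\begin{Defn}
A \emph{Kripke model} of $\mathrm T$ is a poset $P$ together with a functor
$M \colon \Cl(\mathrm T) \to \Ps(P)$ preserving finite limits and dependent
products. A type $\Gamma \vdash A$ is \emph{valid} in $M$ if the map
$M(\Gamma.A) \to M(\Gamma)$ has a section.
\end{Defn}

This is the homotopy-invariant notion of model. Its comparison with strict
interpretations is the internal language problem studied in~\cite{KL,Cherradi},
and plays no part in what follows.

\begin{Thm}\label{complete}
Every type theory $\mathrm T$ has a fully faithful Kripke model. Consequently, a
type is inhabited in $\mathrm T$ if and only if it is valid in every Kripke
model.
\end{Thm}
\begin{proof}
The Yoneda embedding of $\Cl(\mathrm T)$ is fully faithful and preserves finite
limits. It also preserves dependent products, as we see by mapping out of
representables. We obtain the required model $M$ by composing it with the
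functor $p^\ast$ of Proposition~\ref{poset}. An inhabited type is valid in every
model. Conversely, if $\Gamma \vdash A$ is valid in $M$, then by full
faithfulness $\Gamma.A \to \Gamma$ has a section in $\Cl(\mathrm T)$, and so $A$
is inhabited.
\end{proof}

We end by returning to the two-dimensional theory, in which identity types are
\emph{discrete}: that is, any two propositionally equal identity proofs are
definitionally equal, and any proof of their equality is a reflexivity proof.

\begin{Cor}
Let $\mathrm T$ be a type theory satisfying the rules for discrete identity
types of~\cite{Garner}. Then $\mathrm T$ has a fully faithful model in the
prestacks of groupoids on a poset, and so is complete for such models.
\end{Cor}
\begin{proof}
By discreteness, the twice-iterated identity types of $\mathrm T$ are
propositions, so that every object of $\Cl(\mathrm T)$ is $1$-truncated. A left
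exact functor preserves $1$-truncated objects. Hence the model of
Theorem~\ref{complete} takes its values in prestacks of groupoids.
\end{proof}

\end{document}
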